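# Exponentially flat bands in the chiral model of twisted bilayer graphene

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the size of the low-lying bands of the Tarnopolsky–Kruchkov–Vishwanath chiral model, with the Bistritzer–MacDonald potential, as the twisting angle $1/\alpha$ tends to zero. There are $(2\sqrt3+o(1))\alpha$ exponentially small positive bands. For $j\ge2$ the $j$-th band equals $\exp(-\alpha S(j/\alpha)+o(\alpha))$, where $S$ comes from an obstacle problem on the moiré hexagon. In particular we find the exact exponential size of the gap above a flat band.

## 1. Introduction

This paper concerns the small angle limit of the chiral model [SGG, TKV] of twisted bilayer graphene [BM]. In the conventions of Becker–Humbert–Zworski [BHZ1] the Hamiltonian is

$$H(\alpha)=\begin{pmatrix}0&D(\alpha)^*\\ D(\alpha)&0\end{pmatrix},\qquad D(\alpha)=\begin{pmatrix}2D_{\bar z}&\alpha U(z)\\ \alpha U(-z)&2D_{\bar z}\end{pmatrix},\qquad U(z)=-iK\sum_{\ell=0}^2\omega^\ell e^{i\langle z,\omega^\ell K\rangle},$$

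where $\omega=e^{2\pi i/3}$, $K=\frac43\pi$ and $\langle z,w\rangle=\operatorname{Re}z\bar w$. The parameter $\alpha>0$ is proportional to the reciprocal of the angle. For $\gamma\in\Lambda=\mathbb Z+\omega\mathbb Z$ put

$$\mathscr L_\gamma u(z)=\operatorname{diag}(e^{i\langle\gamma,K\rangle},e^{-i\langle\gamma,K\rangle})\,u(z+\gamma),\qquad L^2_k=\{u\in L^2_{\rm loc}(\mathbb C;\mathbb C^2):\mathscr L_\gamma u=e^{i\langle k,\gamma\rangle}u\}.$$

The Bloch eigenvalues of $H(\alpha)$ are $\pm E_j(\alpha,k)$, where $0\le E_1\le E_2\le\cdots$ are the singular values of $D(\alpha)$ on $L^2_k$. The parameter $\alpha$ is *magic* if $E_1(\alpha,\cdot)\equiv0$. A magic $\alpha$ is *simple* if $E_2(\alpha,\cdot)>0$.

Becker–Embree–Wittsten–Zworski [BEWZ] discovered that at least $c\alpha$ bands are $O(e^{-c\alpha})$. This leaves three questions: how many such bands there are, how small they are, and how well a flat band is separated from them. By [BHZ1, BHZ2] that separation is positive, but we know of no earlier estimate for it from below as $\alpha\to\infty$. We answer all three questions. The first answer is explicit.

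**Theorem 1.** *Suppose that $E=E(\alpha)$ satisfies $e^{-o(\alpha)}\le E\le o(\sqrt\alpha)$. Then, uniformly in $k$,*

$$\#\{j\ge1:E_j(\alpha,k)\le E\}=(2\sqrt3+o(1))\,\alpha,\qquad\alpha\to+\infty.$$

To describe the individual bands we treat $\bar z$ as an independent variable $w$. Put $\kappa=\frac23\pi$, $\varrho=e^{i\pi/3}$ and

$$f(z,w)=\sum_{\ell=0}^2\omega^\ell e^{i\kappa(\bar\omega^\ell z+\omega^\ell w)},\qquad f_\pm(z,w)=f(\pm z,\pm w),\qquad q=f_+f_-,$$

so that $U(z)=-2i\kappa f(z,\bar z)$. Let $\mathsf H$ be the open hexagon whose vertices are the stacking points $\varrho^jz_0$, $z_0=e^{i\pi/6}/\sqrt3$. The *spokes* $[0,\varrho^jz_0]$ cut it into six triangles. We write $\Gamma$ for the union of $\partial\mathsf H$ and the spokes. Define

$$\Phi(z)=\kappa\operatorname{Re}\int_0^{\bar z}\sqrt{q(z,w)}\,dw,\qquad z\in\overline{\mathsf H},\tag{1.1}$$

integrating along the segment, with the branch fixed by $\sqrt{q(z,0)}\sim3\kappa z$.

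Let $\Psi$ be the continuous function on $\overline{\mathsf H}$ with the following properties. It is harmonic in the six triangles and equals $\Phi$ on $\partial\mathsf H$. On the spokes it is given by (1.1) with $\bar z$ replaced by $w_*(z)$, the first zero of $q(z,\cdot)$ on the ray through $\bar z$. In §2 we show that these definitions make sense, that $\Phi$ is subharmonic, and that $\Phi\le\Psi$.

For $0\le s\le\infty$ let $v_s$ be the largest subharmonic function on $\mathsf H$ with $v_s\le\min(\Psi,\Phi+s/2)$, and put

$$N(s)=\frac1{2\pi}\int_{\{v_s=\Phi+s/2\}}\Delta\Phi,\qquad S_0=2\max_{\overline{\mathsf H}}(v_\infty-\Phi).$$

**Theorem 2.** *We have $S_0>0$. The function $N$ is continuous, decreases strictly from $2\sqrt3$ to $0$ on $[0,S_0]$, and vanishes for $s\ge S_0$. For every $s>0$, uniformly in $k$,*

$$\#\{j\ge1:E_j(\alpha,k)\le e^{-s\alpha}\}=(N(s)+o(1))\,\alpha .$$

Let $S:[0,2\sqrt3]\to[0,S_0]$ be the inverse of $N$, extended by $0$ to $[2\sqrt3,\infty)$. Our main result gives the size of every band except the first.

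**Theorem 3.** *Uniformly for $k\in\mathbb C$ and $2\le j\le\alpha^2$,*

$$E_j(\alpha,k)=\exp\big(-\alpha S(j/\alpha)+o(\alpha)\big).$$

*In particular $E_2(\alpha,k)=e^{-S_0\alpha+o(\alpha)}$. Whenever a large $\alpha>0$ is magic, this is the gap between the flat band and the rest of the spectrum.*

**Remarks.** 1. The first band has to be excluded, since $E_1(\alpha,\pm K)=0$. For it we obtain only $E_1\le e^{-S_0\alpha+o(\alpha)}$. We do not compute prefactors, and we do not locate the magic angles.

2. The closest results concern the scalar operator $\partial_{\bar z}+\alpha\,\partial_{\bar z}\varphi$ with a given real function $\varphi$. Sjöstrand–Vogel [SV] studied its exponentially small singular values. Hitrik–Sjöstrand–Vogel [HSV] counted them using a double obstacle problem, and the idea that an obstacle problem governs the count is theirs. The operator $D(\alpha)$ is a system with turning points at the stacking points, and no weight is given in advance.

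3. Hitrik–Zworski [HZ] proved exponential decay of zero modes near $\partial\mathsf H$, where a Poisson bracket proportional to $\Delta\Phi$ vanishes. WKB phases for a related scalar model are studied by Dyatlov–Zeng–Zworski [DZZ]. Multiplication by theta quotients, used in §3 and §5, comes from [TKV, BHZ1]. See [Zw] for a survey.

4. The main new tool is an exact identity, Proposition 3.1. In one symmetry class it turns $D(\alpha)$ into a *positive* form on holomorphic functions, with a weight supported on $\Gamma$. This is the source of the lower bounds on $E_j$.

**Pseudo-magnetic field.** The quantity $\alpha\Delta\Phi$ acts as a magnetic field. Near $z=0$ it reduces to the constant field of the pseudo-Landau level picture [LLD], and $2\sqrt3\,\alpha$ is the number of its flux quanta per moiré cell. Theorem 3 says that the second band lies exponentially close to the first, at the same exponential scale as any fixed number of further bands.

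**Notation.** We write $X\lesssim Y$ if $X\le e^{o(\alpha)}Y$ uniformly in all other variables. Norms without subscripts are those of $L^2(\mathsf H)$.

## 2. Solutions of the complexified equation

### 2.1. Symmetries

We work with

$$\mathcal D=\tfrac i2D(\alpha)=\partial_{\bar z}+\alpha\kappa F(z,\bar z),\qquad F=\begin{pmatrix}0&f_+\\ f_-&0\end{pmatrix}.$$

Let $M(z,w)$ be the entire solution of $\partial_wM=-\alpha\kappa FM$, $M(z,0)=I$. The local solutions of $\mathcal Du=0$ are $u=M(z,\bar z)c(z)$ with $c$ holomorphic, and we extend them by $u(z,w)=M(z,w)c(z)$. The Wronskian $W(u,v)=\det(u,v)$ satisfies

$$\partial_{\bar z}W(u,v)=W(\mathcal Du,v)+W(u,\mathcal Dv).$$

From the definition of $f$,

$$f(z+\gamma,w+\bar\gamma)=e^{i\langle\gamma,K\rangle}f(z,w),\quad f(\omega z,\bar\omega w)=\omega f(z,w),\quad\overline{f(\bar z,\bar w)}=f_-(z,w),\tag{2.1}$$

$$f(z,w)=3i\kappa z-\tfrac32\kappa^2w^2+o(|z|+|w|^2).\tag{2.2}$$

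Three unit vectors add up to zero only if they form an equilateral triangle. Hence $q(z,\bar z)$ vanishes in $\overline{\mathsf H}$ only at $0$ and at the vertices.

By (2.1), solutions are preserved by $\mathscr L_\gamma$ and by

$$\mathscr Ru(z)=\begin{pmatrix}0&1\\-1&0\end{pmatrix}u(\varrho z),\qquad\mathscr Tu(z)=\begin{pmatrix}0&1\\1&0\end{pmatrix}\overline{u(\bar z)}.$$

We attach a solution to each lattice point:

$$a_0=M\,(1,i)^t,\qquad a_\gamma=\mathscr L_{-\gamma}a_0,\qquad A(z)=W(a_0,a_1).$$

Comparing initial values gives $\mathscr Ra_\gamma=ia_{\bar\varrho\gamma}$, $\mathscr Ta_0=-ia_0$ and $\mathscr Ta_1=-ia_1$. Therefore

$$A(1-z)=A(z)=\overline{A(\bar z)},\qquad W(a_\gamma,a_{\gamma+\varrho^j})(z)=(-1)^jA(\bar\varrho^j(z-\gamma)).\tag{2.3}$$

For $\alpha=0$ we have $A=\sqrt3$.

### 2.2. Positivity

Let $T_0$ be the closed triangle with vertices $0,\bar z_0,z_0$. Put $T_j=\varrho^jT_0$, $\Sigma=T_0\cup[\bar\varrho,\varrho]$, and $h_+=\bar\omega f_+$, $h_-=\omega f_-$. The next lemma is proved in the Appendix.

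**Lemma 2.1.** *For $z\in\Sigma$ and $0\le w\le1$,*

$$c(|z|+w^2)\le\operatorname{Re}h_\pm(z,w)\le|h_\pm(z,w)|\le C(|z|+w^2).$$

Since $h_\pm(1-z,1-w)=h_\mp(z,w)$, the analogous statement holds for $z\in1-T_0$. On these sets $\sqrt q=\sqrt{h_+}\sqrt{h_-}$ has nonnegative real part. Starting from this branch we put

$$P(z,w)=\kappa\int_0^w\sqrt{q(z,w')}\,dw',\qquad Q(z)=P(z,1).$$

**Lemma 2.2.** *(a) The matrix transporting solutions of $\partial_wu=-\alpha\kappa Fu$ along a segment $I$ has norm $\lesssim\exp(\alpha\kappa\int_I|\operatorname{Re}(\sqrt q\,dw)|)$, uniformly for $z$ and $I$ in bounded sets.*

*(b) On $\Sigma$ we have $A\neq0$ and $\log|A|=\alpha\operatorname{Re}Q+o(\alpha)$. On $[\bar\varrho,\varrho]$ we have $A>0$.*

*Proof.* (a) Cut $I$ into pieces of length $L/\alpha$ and freeze $F$ on each piece. A bounded trace-free $2\times2$ matrix $B$ with eigenvalues $\pm\lambda$ satisfies $\|e^{LB}\|\le C(1+L)e^{L|\operatorname{Re}\lambda|}$. Let $\alpha\to\infty$ and then $L\to\infty$.

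(b) For $v=(u_1,-\omega u_2)$ the equation on $[0,1]$ reads $v_1'=\alpha\kappa h_+v_2$, $v_2'=\alpha\kappa h_-v_1$. By Lemma 2.1, $\operatorname{Re}(v_1\bar v_2)\pm\varepsilon|v|^2$ is nondecreasing for a small fixed $\varepsilon$.

The ratio $\xi=v_2/v_1$ equals $e^{i\pi/6}$ for $a_0$ at $w=0$, and $e^{5i\pi/6}$ for $a_1$ at $w=1$. Hence for $a_0$ it stays in a fixed compact subset of the right half-plane, and $|A|\asymp|a_0(z,1)|$. In particular $A\ne0$.

For $a_0$ we have $\xi'=\alpha\kappa(h_--h_+\xi^2)$ and $(\log v_1)'=\alpha\kappa h_+\xi$. Rescale $w$ by $\alpha$ at a point of $(0,1)$. Any limit of $\xi$ is a complete trajectory of a constant coefficient Riccati equation, and it lies in the right half-plane. Nonconstant trajectories tend to $-\sqrt{h_-/h_+}$ in backward time, so the limit is $\sqrt{h_-/h_+}$. Bounded convergence gives the asymptotics, uniformly in $z$.

On $[\bar\varrho,\varrho]$ the function $A$ is real by (2.3). It is positive by continuity in $\alpha$. ∎

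### 2.3. Turning points

Let $\Theta$ be the triangle with vertices $0,1,\bar\varrho$ in the $w$-plane. Put $\mu=\frac12(1+\bar\varrho)$, and let $\Theta'$ be the half of $\Theta$ with vertices $0,1,\mu$.

**Lemma 2.3.** *Let $z\in(0,z_0]$ and $z'=\bar\omega(z-1)\in[z_0,\varrho]$. Then $q(z,\cdot)$ has exactly one zero $w_*(z)$ in $\Theta$. It is simple and lies on $(0,\mu)$. The function $\operatorname{Re}P$ is nondecreasing along both arcs of $\partial\Theta'$ from $0$ to $1$, and*

$$2P(z,w_*)=\operatorname{Re}\big(Q(z)+Q(\bar z)-Q(z')\big).\tag{2.4}$$

*Moreover $|w_*(z)|>|z|$ for $z\ne z_0$, and $w_*(z)\to0$ as $z\to0$.*

*Proof.* Parametrize the sides of $\Theta$ clockwise by $w=w_j+\bar\omega^jx$, $0\le x\le1$, where $(w_0,w_1,w_2)=(0,1,\bar\varrho)$. By (2.1), on the $j$-th side

$$h_+(z,w)=h_+(z^{(j)},x),\qquad h_-(z,w)=\bar\omega^jh_-(z^{(j)},x),\qquad(z^{(0)},z^{(1)},z^{(2)})=(z,z',1-\bar z).$$

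By Lemma 2.1, $|\arg h_+|<\pi/2$, and a continuous branch of $\arg h_-$ stays within $\pi/2$ of $-2\pi j/3$. So $q$ has exactly one zero in $\Theta$, counted with multiplicity. Also, the continuation of $\sqrt q\,dw$ along the boundary equals $(-1)^j\sqrt{q(z^{(j)},x)}\,dx$ on the $j$-th side.

From (2.1), $q(z,\bar\varrho\bar w)=\omega\,\overline{q(z,w)}$. Hence the zero lies on $(0,\mu)$, and $q\,dw^2$ is real on that segment. At $w=0$ the form $\operatorname{Re}(\sqrt q\,dw)$ is positive in the directions of both sides, hence also in the direction of $\mu$. Thus $\sqrt q\,dw$ is positive on $(0,w_*)$ and imaginary on $(w_*,\mu)$.

Together with the sign on the side $j=1$, this gives the monotonicity. Shrinking $\partial\Theta$ onto $[0,w_*]$ gives (2.4). By (2.2), $|w_*|\sim(2|z|/\kappa)^{1/2}$ as $z\to0$. The inequality $|w_*|>|z|$ persists because $q(z,\bar z)\neq0$ on the open spoke. ∎

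### 2.4. Growth on the real torus

**Proposition 2.4.** *The function $\Phi$ is well defined, continuous on $\overline{\mathsf H}$, real analytic on $\mathsf H\setminus\{0\}$, and invariant under the symmetries of $\mathsf H$. On $[\bar z_0,z_0]$ we have $2\Phi=\operatorname{Re}Q$. For $z\in T_0$,*

$$|a_0(z,\bar z)|\lesssim e^{\alpha\Phi(z)},\qquad|a_1(z,\bar z)/A(z)|\lesssim e^{-\alpha\Phi(z)}.$$

*Proof.* Let $R_+$ be the open triangle with vertices $0,1,z_0$, and let $R_-$ be its complex conjugate. Consider the estimates

$$|a_0(z,w)|\lesssim e^{\alpha\operatorname{Re}P(z,w)},\qquad|a_1(z,w)|\lesssim e^{\alpha\operatorname{Re}(Q(z)-P(z,w))}.\tag{2.5}$$

By Lemmas 2.1 and 2.2(a), they hold for $z$ in the closure of $R_+$ and $w\in[0,1]$. For $z\in(0,z_0]$, Lemmas 2.3 and 2.2(a) give them for $w\in\partial\Theta'$. The maximum principle in $w$ extends them to $w\in R_-\subset\Theta'$, where also $q\ne0$. The reflection $(z,w)\mapsto(1-\bar z,1-\bar w)$ exchanges the two estimates and gives the same conclusions for $z\in[z_0,1)$.

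Now fix $\zeta\in R_+$. There is a conformal map $\sigma:R_+\to R_-$, continuous up to the boundary, which preserves $[0,1]$ and satisfies $\sigma(\zeta)=\bar\zeta$. To construct it, map the rhombus with vertices $0,\bar z_0,1,z_0$ onto the unit disc by a map commuting with conjugation. If $t_0$ is the image of $\zeta$, take $t\mapsto(a-t)/(1-at)$ with $a=2\operatorname{Re}t_0/(1+|t_0|^2)$.

For $0<x<1$ and $0\le\tau<1$ put $w_\tau(z)=\tau\sigma(z)+(1-\tau)x$. If $z\in\partial R_+$, the point $(z,w_\tau(z))$ is of one of the kinds treated above, and $q(z,w_\tau(z))\ne0$. Deforming $\tau$ to $0$ and using the argument principle, we see that $q(z,w_\tau(z))\ne0$ in $R_+$ as well.

Hence $P(z,w_\tau(z))$ is holomorphic in $R_+$. The maximum principle in $z$ gives (2.5) at $(\zeta,w_\tau(\zeta))$, with an $o(\alpha)$ independent of $\zeta$ and $\tau$. Letting $\tau\to1$ gives (2.5) at $(\zeta,\bar\zeta)$.

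Letting $x\to0$, Hurwitz's theorem shows that $q(\zeta,\tau\bar\zeta)\ne0$ for $0\le\tau\le1$. The same holds for real $\zeta\in(0,1)$ by Lemma 2.1, and on the open spoke by Lemma 2.3. Since $q(\varrho z,\bar\varrho w)=\omega q(z,w)$ and $\overline{q(\bar z,\bar w)}=q(z,w)$, the function $\Phi$ is well defined, analytic and symmetric. It equals $\operatorname{Re}P(z,\bar z)$ on $T_0$.

The reflection used above gives $2\Phi=\operatorname{Re}Q$ on the edge. The estimates follow from (2.5), Lemma 2.2(b) and the symmetry $\mathscr T$. ∎

**Lemma 2.5.** *On $\mathsf H$ the function $\Delta\Phi$ is bounded, and it is positive almost everywhere. Moreover $\int_{\mathsf H}\Delta\Phi=4\sqrt3\,\pi$.*

*Proof.* We have $\Delta\Phi=4\kappa\operatorname{Re}\beta$, where $\beta=(\partial_z\sqrt q)(z,\bar z)$. Put $\phi_\ell=2\sqrt3\kappa\operatorname{Im}(\bar\omega^\ell z)$, $c_\ell=\cos\phi_\ell$ and $s_\ell=\sin\phi_\ell$. On $w=\bar z$,

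$$q=2\sum\bar\omega^\ell c_\ell,\qquad\partial_zq=2i\sqrt3\kappa\sum\omega^\ell s_\ell .$$

At a vertex $\partial_zq=0$, and $|q|$ is comparable to the distance from the vertex by Lemma 2.3. As $z\to0$ we have $\beta\to3\kappa$. So $\beta$ is bounded.

Since $\sum\phi_\ell=0$, we have $s_{\ell+1}s_{\ell+2}=c_{\ell+1}c_{\ell+2}-c_\ell$, and this yields

$$\operatorname{Im}\Big[\Big(\sum\omega^\ell s_\ell\Big)^2\sum\omega^\ell c_\ell\Big]=\tfrac{\sqrt3}2(c_0-c_1)(c_1-c_2)(c_0-c_2).$$

The right side does not vanish in the open triangle with vertices $0,\frac12,z_0$. So $\beta^2\notin\mathbb R$ there, and $\operatorname{Re}\beta$ keeps the positive sign it has near $0$. The rest of $\mathsf H$ follows by symmetry.

On the edge $z=\frac12+iy$ put $t=2\sin(\pi y/\sqrt3)\in[-1,1]$. Then $\sqrt q\,dy=\frac{\sqrt3}\pi\sqrt{1-t^2}\,dt$. By Green's formula, $\int_{\mathsf H}\beta=3\int\sqrt q\,dy=\frac32\sqrt3$. ∎

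By (2.4), $\Psi$ is continuous on $\Gamma$ and $\Psi(0)=\Phi(0)=0$. By Lemma 2.3, $\Phi\le\Psi$ on $\Gamma$. By Lemma 2.5 the same inequality holds on all of $\mathsf H$.

## 3. A positive form on the hexagon

### 3.1. Green's formula

On $T_j$ put $b=a_{\varrho^j}/W(a_0,a_{\varrho^j})$. Then

$$W(a_0,b)=1,\qquad|a_0|\lesssim e^{\alpha\Phi},\qquad|b|\lesssim e^{-\alpha\Phi}\qquad\text{on }\mathsf H.\tag{3.1}$$

Any $u$ can be written on $\mathsf H$ as

$$u=\eta\,a_0-\psi\,b,\qquad\psi=W(u,a_0),\qquad\eta=W(u,b).$$

Let $m$ be the function on $\Gamma$ which is invariant under rotation by $\varrho$ and satisfies

$$m=1/A\ \text{ on }[\bar z_0,z_0],\qquad m(z)=A(z')/|A(z)|^2\ \text{ on }[0,z_0].$$

Lemma 2.2(b), (2.4) and Proposition 2.4 show that

$$m>0,\qquad m=e^{-2\alpha\Psi+o(\alpha)}.\tag{3.2}$$

Let $\wp$ be the Weierstrass function of $\Lambda$. It satisfies $\wp(\varrho z)=\bar\omega\wp(z)$, and its zeros are the stacking points, all simple. It is positive on the open vertical edges of $\mathsf H$ and negative on the open vertical spokes.

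As in [BHZ1], put $L^2_{0,p}=\{u\in L^2_0:u(\omega z)=\bar\omega^pu(z)\}$. We call $\phi\in H^1(\mathsf H)$ *admissible* if it is holomorphic near $0$ and $\phi(\omega z)=\bar\omega\phi(z)$. Such a function is $O(z^2)$ at $0$. Define

$$\phi^\sharp(z)=\overline{\phi(-\bar z)},\qquad\mathcal B(\psi,\phi)=\int_\Gamma\psi\bar\phi\,m\,|\wp|\,|dz|,$$

$$\|\phi\|_\Gamma^2=\mathcal B(\phi,\phi),\qquad\|\phi\|_\Phi=\|z^2\wp\,\phi\,e^{-\alpha\Phi}\|.$$

**Proposition 3.1.** *Let $u\in L^2_{0,1}\cap H^1_{\rm loc}$ and $g=\mathcal Du$. For every admissible $\phi$,*

$$\mathcal B(\psi,\phi)=2\int_{\mathsf H}\wp\,\big(W(g,b)\,\phi^\sharp-\eta\,(\partial_{\bar z}\phi)^\sharp\big).\tag{3.3}$$

*Consequently $\mathcal D:L^2_{0,1}\cap H^1_{\rm loc}\to L^2_{0,0}$ is invertible.*

*Proof.* Put $\chi=\wp\phi^\sharp$. Then $\chi\in H^1(\mathsf H)$, and the form $\eta\chi\,dz$ is invariant under rotation by $\omega$. In $T_j$ we have $\partial_{\bar z}\eta=W(g,b)$. So $\sum_j\oint_{\partial T_j}\eta\chi\,dz$ equals $i$ times the right side of (3.3). By rotation invariance, it suffices to evaluate the boundary terms on the vertical edges and the vertical spokes.

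*Edges.* Since $\mathscr L_\gamma u=u$, we have $W(u,a_\gamma)(z)=\psi(z-\gamma)$. On the two vertical edges, (2.3) then gives $\eta\,dz=i\,\psi(-\bar z)\,m\,|dz|$. Hence $\eta\chi\,dz=i\,(\psi\bar\phi)(-\bar z)\,m|\wp||dz|$, and $m|\wp|$ is invariant under $z\mapsto-\bar z$.

*Spokes.* On $[0,z_0]$ the difference $b|_{T_1}-b|_{T_0}$ is a multiple of $a_0$. Taking the Wronskian with $a_1$ and using (2.3), we find that it equals $m\,a_0$. Applying $\mathscr R$, the jump of $\eta$ from $T_j$ to $T_{j+1}$ is $(-1)^jm\psi$.

The vertical spokes correspond to $j=1,4$. On them $(-1)^jdz=-i|dz|$, $\wp=-|\wp|$ and $\phi^\sharp=\bar\phi$. So they contribute $i\int\psi\bar\phi\,m|\wp||dz|$. This proves (3.3).

If $g=0$, then $\psi$ is admissible and holomorphic, and (3.3) gives $\|\psi\|_\Gamma=0$. Hence $\psi=0$. Then $\eta$ is holomorphic in each $T_j$ and vanishes on its edge, so $u=0$. Finally, $\mathcal D$ has index zero, being a compact perturbation of the invertible operator $\partial_{\bar z}$. ∎

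### 3.2. Changing the boundary conditions

Let $B$ be a disc of radius $1/\alpha$. On $2B$ the operator $\mathcal D$ is conjugate to $\partial_{\bar z}$ by a uniformly bounded matrix with uniformly bounded inverse. The Cauchy transform and the maximum principle therefore give

$$\|u\|_{L^2(B)}\le C\|u\|_{L^2(2B\setminus B)}+C\alpha^{-1}\|\mathcal Du\|_{L^2(2B)}.\tag{3.4}$$

Subtracting from $u$ a cut-off local solution gives a linear map $u\mapsto\tilde u$, which changes $u$ only in $2B+\Lambda$, such that

$$\mathcal D\tilde u=0\ \text{ on }B,\qquad\alpha\|\tilde u-u\|+\|\mathcal D\tilde u\|\le C\|\mathcal Du\|.\tag{3.5}$$

If $B$ is centred at $0$, this map can be chosen to preserve each $L^2_{0,p}$.

For $X=L^2_k$ or $L^2_{0,p}$, let $n(X,E)$ be the number of singular values of $\mathcal D|_X$ in $[0,E]$. It is the largest dimension of a subspace of $X$ on which $\|\mathcal Du\|\le E\|u\|$.

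We also use the theta quotients of [BHZ1, §3.1], multiplied by $e^{i\langle k,z\rangle}$. These are meromorphic functions $\vartheta_k$, continuous in $k$, with $\vartheta_k(z+\gamma)=e^{i\langle k,\gamma\rangle}\vartheta_k(z)$. Each has at most simple poles on $\Lambda$ and at most one zero modulo $\Lambda$. We may assume that $k$ ranges over a bounded set.

**Lemma 3.2.** *Let $(X,X')$ be $(L^2_k,L^2_{k'})$ or $(L^2_{0,p},L^2_{0,p-1})$. For $E\le1$ and large $\alpha$,*

$$n(X',C\alpha^3E)\ge n(X,E)-4.$$

*Proof.* Let $G=\vartheta_{k'-k}$ in the first case and $G=\wp$ in the second. Take a subspace of $X$ on which $\|\mathcal Du\|\le E\|u\|$, and apply (3.5) at $0$. Near $0$ we then have $\tilde u=Mc$ with $c$ holomorphic. Impose the four conditions $c(0)=c'(0)=0$.

Now $G\tilde u\in X'\cap H^1_{\rm loc}$ and $\|\mathcal D(G\tilde u)\|\le C\alpha^2E\|u\|$. By (3.4) at the zeros of $G$, we also have $\|u\|\le C\alpha\|G\tilde u\|$. ∎

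### 3.3. An a priori estimate

**Proposition 3.3.** *Let $u\in L^2_{0,1}\cap H^1_{\rm loc}$, and suppose that $g=\mathcal Du$ vanishes for $|z|<1/\alpha$. There is an admissible holomorphic function $\psi_0$, depending linearly on $u$, such that*

$$\|u\|\lesssim\|g\|+\|\psi_0\|_\Gamma+\|\psi_0\|_\Phi,\qquad\|\psi_0\|_\Gamma^2\lesssim\|g\|\big(\|\psi_0\|_\Gamma+\|\mathbf 1_{\operatorname{supp}g}\,\psi_0^\sharp\|_\Phi\big).$$

*Proof.* Hörmander's theorem [Hö, §4.4] states that, on a bounded planar domain, $\partial_{\bar z}$ has a right inverse on $L^2(e^{-\varphi})$ whose norm is bounded independently of the subharmonic weight $\varphi$. We apply it on $(1+\delta)\mathsf H$ with $\varphi=2\alpha\Phi(z/(1+\delta))$, where $\delta\to0$ slowly as $\alpha\to\infty$.

Let $\gamma\in L^2(\mathsf H)$ be invariant under rotation by $\omega$ and vanish for $|z|<1/\alpha$. Extend it by zero. The minimal solution $\mathcal H\gamma$ of $\partial_{\bar z}\mathcal H\gamma=\gamma$ is admissible, and

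$$\|e^{-\alpha\Phi}\mathcal H\gamma\|+\|\mathcal H\gamma\|_\Gamma\lesssim\|e^{-\alpha\Phi}\gamma\|.\tag{3.6}$$

The bound on $\Gamma$ follows from (3.2), the inequality $\Phi\le\Psi$, and elliptic and trace estimates on discs of radius $1/\alpha$. These lose only powers of $\alpha$.

Put $\psi_1=\mathcal H(W(g,a_0))$ and $\psi_0=\psi-\psi_1$. Then $\psi_0$ is holomorphic. By (3.1), both norms of $\psi_1$ in (3.6) are $\lesssim\|g\|$. Taking $\phi=\psi_0$ in (3.3) gives the second estimate.

Taking $\phi=\mathcal H\gamma$ in (3.3) gives

$$\Big|\int_{\mathsf H}\wp\,\eta\,\gamma^\sharp\Big|\lesssim(\|g\|+\|\psi\|_\Gamma)\,\|e^{-\alpha\Phi}\gamma\|.$$

The function $\wp\eta$ is invariant under rotation by $\omega$. By duality, the $L^2$ norm of $\wp\eta e^{\alpha\Phi}$ over $|z|>1/\alpha$ is therefore $\lesssim\|g\|+\|\psi_0\|_\Gamma$.

With (3.1), this bounds $z^2\wp\,u$ on $|z|>1/\alpha$ by the right side of the first estimate. We conclude by applying (3.4) at $0$ and at the stacking points. ∎

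## 4. The obstacle problem

Since $\Phi\le v_s\le\Psi$, with equality on $\partial\mathsf H$, the envelope $v_s$ is continuous on $\overline{\mathsf H}$ [Wa]. Put

$$C_s=\{v_s=\Phi+s/2\},\qquad\mu_s=\tfrac1{2\pi}\mathbf 1_{C_s}\Delta\Phi,\qquad\Omega_s=(\mathsf H\setminus\Gamma)\cup\{v_s<\Psi\}.$$

By Poisson modification, $v_s$ is harmonic in $\Omega_s\setminus C_s$. Thus in $\Omega_s$ it solves the classical obstacle problem with the smooth obstacle $\Phi+s/2$. Solutions of that problem are locally $C^{1,1}$ [Ca], and so

$$\Delta v_s=2\pi\mu_s\ \text{ in }\Omega_s,\qquad\Delta v_s\ge2\pi\mu_s\ \text{ in }\mathsf H.\tag{4.1}$$

**Lemma 4.1.** *The number $S_0$ and the function $N(s)=\mu_s(\mathsf H)$ have the properties stated in Theorem 2.*

*Proof.* We have $v_0=\Phi$, so $N(0)=2\sqrt3$ by Lemma 2.5. For $s\ge S_0$ we have $v_s=v_\infty$. This function is harmonic off $\Gamma$, so $N(s)=0$. In particular $S_0>0$.

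For $s<s'$ we have $0\le v_{s'}-v_s\le(s'-s)/2$, and hence $C_{s'}\subset C_s$. By (4.1), the uniformly bounded densities $\mu_s$ depend weakly continuously on $s$ in $\mathsf H\setminus\Gamma$. So $N$ is continuous and nonincreasing.

Suppose that $N(s)=N(s')$ with $s<s'\le S_0$. Then $\mu_s=\mu_{s'}$. By (4.1), $v_{s'}-v_s$ is subharmonic wherever it is positive, so it vanishes identically. Thus $v_{s'}\le\Phi+s/2$.

For small $\varepsilon>0$ the function $(1-\varepsilon)v_{s'}+\varepsilon v_\infty$ is then a competitor in the definition of $v_{s'}$. This forces $v_\infty=v_{s'}$ and $S_0\le s$, a contradiction. ∎

Fix $s>0$, so that $C_s$ is a compact subset of $\mathsf H$. We discretize $\alpha\mu_s$. Take a grid of squares of side $\alpha^{-1/4}$. In each square $\Pi\subset T_0\cup T_1$ not meeting $\Gamma$, place $\lfloor\alpha\mu_s(\Pi)\rfloor$ points on a finer grid, away from $\partial\Pi$. Add their rotations by $\omega$ and $\omega^2$.

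The resulting set $Z_\alpha$ has $(N(s)+o(1))\alpha$ points, all within $o(1)$ of $C_s$. They are at distance at least $c\alpha^{-1/2}$ from each other and from $\Gamma$. Because of this separation, uniformly on $\overline{\mathsf H}$,

$$\frac1\alpha\sum_{\zeta\in Z_\alpha}\log\max(|z-\zeta|,\alpha^{-1})\longrightarrow p(z):=\int\log|z-\zeta|\,d\mu_s(\zeta).\tag{4.2}$$

By (4.1), $v_s-p$ is subharmonic in $\mathsf H$ and harmonic in $\Omega_s$.

**Lemma 4.2.** *(a) Every admissible holomorphic $\phi$ satisfies $|\phi|\lesssim e^{\alpha\Psi}\|\phi\|_\Gamma$ on compact subsets of $\mathsf H$. If in addition $\phi$ vanishes on $Z_\alpha$, then*

$$\|\phi\|_\Phi\lesssim e^{s\alpha/2}\|\phi\|_\Gamma.$$

*For $s=S_0$ the set $Z_\alpha$ is empty, so this holds without any vanishing condition.*

*(b) Let $(c_\zeta)_{\zeta\in Z_\alpha}$ satisfy $c_{\omega\zeta}=\bar\omega c_\zeta$. Then there is an admissible holomorphic $\phi$ with*

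$$\phi(\zeta)=c_\zeta\,e^{\alpha(\Phi(\zeta)+s/2)}\quad(\zeta\in Z_\alpha),\qquad\|\phi\|_\Gamma\lesssim|c|.$$

*Proof.* (a) Normalize $\|\phi\|_\Gamma=1$. On each $T_j$ the function $\Psi$ is a uniform limit of real parts of functions holomorphic near $T_j$. The Cauchy integral is bounded from $L^2(\partial T_j)$ to $L^2(T_j)$. Hence (3.2) gives

$$\|z^2\wp\,\phi\,e^{-\alpha\Psi}\|\lesssim1.\tag{4.3}$$

The pointwise bound follows from the mean value inequality.

Now let $\phi$ vanish on $Z_\alpha$. Given $\varepsilon>0$, choose $\delta$ so that $C_s\subset\mathsf H'=(1-\delta)\mathsf H$ and $\Psi\le\Phi+\varepsilon$ outside $\mathsf H'$. The function

$$\tilde v=\frac1\alpha\log\Big|\phi(z)\Big/\prod_{\zeta\in Z_\alpha}(z-\zeta)\Big|$$

is subharmonic. By (4.2) and the pointwise bound, $\tilde v\le v_s-p+\varepsilon+o(1)$ on $\partial\mathsf H'$ and on $\mathsf H'\setminus\Omega_s\subset\Gamma\cap\{v_s=\Psi\}$. The maximum principle in $\mathsf H'\cap\Omega_s$ extends this to all of $\mathsf H'$. Using (4.2) again,

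$$|\phi|\lesssim e^{\alpha(v_s+\varepsilon)}\le e^{\alpha(\Phi+s/2+\varepsilon)}\quad\text{in }\mathsf H'.$$

Outside $\mathsf H'$ we use (4.3). Since $\varepsilon$ is arbitrary, (a) follows.

(b) We use the Ohsawa–Takegoshi theorem [OT] in the following form. If $\varphi$ is continuous and subharmonic on a bounded planar domain containing $\zeta$, there is a holomorphic $G$ with $G(\zeta)=1$ and $\int|G|^2e^{-\varphi}\le Ce^{-\varphi(\zeta)}$. The constant depends only on the diameter of the domain.

Apply this on $(1+\delta)\mathsf H$ with $\varphi=2\alpha(v_s-p)(z/(1+\delta))$, where $\delta\to0$ slowly. Multiply $G$ by $\prod_{\zeta'\ne\zeta}(z-\zeta')/(\zeta-\zeta')$. By (4.2) we obtain functions $\phi_\zeta$, holomorphic near $\overline{\mathsf H}$, with

$$\phi_\zeta(\zeta')=\delta_{\zeta\zeta'},\qquad|\phi_\zeta(z)|\lesssim e^{\alpha(v_s(z)-v_s(\zeta))}.$$

On $Z_\alpha$ we have $v_s=\Phi+s/2+o(1)$. Form the linear combination of the $\phi_\zeta$ with the required values and project it onto the admissible functions. The result is $\lesssim e^{\alpha\Psi}|c|$ pointwise and vanishes to second order at $0$. Now (3.2) gives the claim. ∎

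## 5. Proofs of Theorems 1, 2 and 3

*Proof of Theorem 2.* Fix $s>\varepsilon>0$. We claim that for large $\alpha$

$$n(L^2_{0,1},e^{-(s+\varepsilon)\alpha})\le\tfrac13|Z_\alpha|\le n(L^2_{0,1},e^{-(s-\varepsilon)\alpha}).\tag{5.1}$$

Suppose that the first inequality fails. Apply (3.5) at $0$ and impose the $\frac13|Z_\alpha|$ conditions $\psi_0|_{Z_\alpha}=0$. We find $u\ne0$ as in Proposition 3.3 with $\|g\|\le Ce^{-(s+\varepsilon)\alpha}\|u\|$.

By Lemma 4.2(a), $\|\psi_0\|_\Phi\lesssim e^{s\alpha/2}\|\psi_0\|_\Gamma$. Proposition 3.3 then gives $\|\psi_0\|_\Gamma\lesssim e^{s\alpha/2}\|g\|$ and $\|u\|\lesssim e^{s\alpha}\|g\|$. This is a contradiction.

For the second inequality take $c$ as in Lemma 4.2(b). Let $\beta_\alpha(z)=\alpha^2\beta_1(\alpha z)$, where $\beta_1$ is a radial bump function of integral one supported in the unit disc. Define $g\in L^2_{0,0}$ by

$$g=\frac{a_0(z,\bar z)}{\wp(z)}\sum_{\zeta\in Z_\alpha}c_\zeta\,e^{-\alpha\Phi(\zeta)}\beta_\alpha(-\bar z-\zeta),\qquad z\in\mathsf H.$$

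By (3.1), $\|g\|\lesssim|c|$. Let $u=\mathcal D^{-1}g\in L^2_{0,1}$. Since $W(g,a_0)=0$, the function $\psi$ is holomorphic. For holomorphic admissible $\phi$, (3.3) becomes

$$\mathcal B(\psi,\phi)=2\sum_{\zeta\in Z_\alpha}c_\zeta\,e^{-\alpha\Phi(\zeta)}\,\overline{\phi(\zeta)}.$$

Taking $\phi$ from Lemma 4.2(b) gives $e^{s\alpha/2}|c|\lesssim\|\psi\|_\Gamma$. Taking $\phi=\psi$ gives $\|\psi\|_\Gamma^2\lesssim|c|\,\|u\|$, because $|\psi(\zeta)|\lesssim e^{\alpha\Phi(\zeta)}\|u\|$ by (3.1) and the mean value inequality. Hence $e^{s\alpha}\|g\|\lesssim\|u\|$ on a space of dimension $\frac13|Z_\alpha|$. This proves (5.1).

Since $N$ is continuous, $n(L^2_{0,1},e^{-s\alpha})=(\frac13N(s)+o(1))\alpha$. By Lemma 3.2 the same holds for the other two spaces $L^2_{0,p}$. Adding the three counts gives the result for $k=0$, and Lemma 3.2 extends it to all $k$. ∎

*Proof of Theorem 3.* We have the trivial bound $E_j\le C(\alpha+\sqrt j)$. Combined with Theorem 2, applied to a finite net of values of $s$, it gives the upper bound for $E_j$. For any $\varepsilon>0$, Theorem 2 also gives the lower bound in the range $j\ge\varepsilon\alpha$. Since $S$ is continuous, it remains to prove

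$$E_2(\alpha,k)\gtrsim e^{-S_0\alpha}.\tag{5.2}$$

We first construct a meromorphic frame. Let $\chi$ be a radial cut-off, equal to $1$ for $|z|\le1$ and supported in $|z|<2$. The columns of $g=\partial_{\bar z}[\chi(\alpha z)]\,z^{-1}M(z,\bar z)$, extended by $\mathscr L_\gamma$, lie in $L^2_{0,0}$. They have polynomially bounded norms and are supported in $1/\alpha\le|z|\le2/\alpha$.

Apply Proposition 3.3 to each column of $\mathcal D^{-1}g$. Since $\Psi(0)=\Phi(0)=0$, the pointwise bound in Lemma 4.2(a) gives $\|\mathbf 1_{\operatorname{supp}g}\psi_0^\sharp\|_\Phi\lesssim\|\psi_0\|_\Gamma$. Hence $\|\psi_0\|_\Gamma\lesssim1$. Lemma 4.2(a) with $s=S_0$ then gives $\|\mathcal D^{-1}g\|\lesssim e^{S_0\alpha/2}$. Put

$$\mathcal G=\chi(\alpha z)\,z^{-1}M(z,\bar z)-\mathcal D^{-1}g,$$

extended by $\mathscr L_\gamma$. Then $\mathcal D\mathcal G=0$ off $\Lambda$, and $\mathcal G=M(z^{-1}I+O(z^2))$ at $0$. So $\det\mathcal G$ is an elliptic function equal to $z^{-2}+O(z)$ at $0$. Using also elliptic estimates, we obtain

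$$\det\mathcal G=\wp,\qquad\sup_{\mathsf H}|z\,\mathcal G|\lesssim e^{S_0\alpha/2}.\tag{5.3}$$

Now let $u\in L^2_k\cap H^1_{\rm loc}$. By (3.5) we may assume that $\mathcal Du=0$ on the discs of radius $1/\alpha$ about $0$ and $\pm z_0$. Put $c=\operatorname{adj}(\mathcal G)\,u$. Its components have the multipliers of $\vartheta_k$ and at most simple poles on $\Lambda$. Moreover,

$$\mathcal Gc=\wp u,\qquad\partial_{\bar z}c=\operatorname{adj}(\mathcal G)\,\mathcal Du\quad\text{off }\Lambda.$$

Such components are sections of a line bundle of degree one on $\mathbb C/\Lambda$. On that bundle $\partial_{\bar z}$ is surjective, with kernel $\mathbb C\vartheta_k$, and by compactness it has a right inverse bounded uniformly in $k$. Hence

$$c=c_0+\vartheta_k\mathbf v,\qquad\|zc_0\|\lesssim e^{S_0\alpha/2}\|\mathcal Du\|,$$

where $\mathbf v\in\mathbb C^2$ depends linearly on $u$.

The function $\vartheta_k$ has at most one zero. So we can choose $z_1\in\{z_0,-z_0\}$ such that $|\vartheta_k(z_1)|$ is bounded below uniformly in $k$. The zero of $\det\mathcal G$ at $z_1$ is simple, so $\mathcal G(z_1)$ has rank one.

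Impose the single linear condition $\mathbf v\perp\ker\mathcal G(z_1)$. Then $|\mathcal G(z_1)\mathbf v|=\|\mathcal G(z_1)\|\,|\mathbf v|$. Since $\mathcal G(z_1)c(z_1)=0$ and $c_0$ is holomorphic near $z_1$,

$$|\mathbf v|\le C|c_0(z_1)|\lesssim\|zc_0\|.$$

By (5.3), $\|z^2\wp u\|\lesssim e^{S_0\alpha}\|\mathcal Du\|$. By (3.4) the same bound holds for $\|u\|$. Every two-dimensional space contains a nonzero $u$ satisfying our one condition, so (5.2) follows from the min-max principle. ∎

*Proof of Theorem 1.* The lower bound follows from Theorem 2 by letting $s\to0$.

For the upper bound fix a large $L$. Tile $\mathbb C/\Lambda$ by parallelograms of side about $L\alpha^{-1/2}$. Enlarge each by a layer of width $L^{1/2}\alpha^{-1/2}$ to a parallelogram $\Pi_i$. Take a subordinate partition $\sum\chi_i^2=1$ with $|\nabla\chi_i|\le C(\alpha/L)^{1/2}$. Then

$$\sum\|\mathcal D(\chi_iu)\|^2=\|\mathcal Du\|^2+\sum\|u\,\partial_{\bar z}\chi_i\|^2.$$

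So $n(L^2_k,E)\le\sum n_i$, where $n_i$ counts the Dirichlet singular values of $\mathcal D$ on $\Pi_i$ below $E'=C(\alpha/L)^{1/2}$.

If $\mathsf a$ is real-affine, $\partial_{\bar z}+\mathsf a$ is a Landau operator with constant field $B=4\operatorname{Re}\partial_z\mathsf a$. By Dirichlet bracketing, as in [CdV], its Dirichlet counting function on $\Pi_i$ is at most $|\Pi_i|$ times its integrated density of states. So it has at most $|\Pi_i|(B_+/2\pi+C\lambda^2)$ Dirichlet singular values below $\lambda$.

Let $r_i$ be the distance from $\Pi_i$ to the stacking points, and suppose first that $r_i\ge\alpha^{-2/5}$. The matrix $V$ with columns $(\sqrt{f_+/f_-},\pm1)^t$ diagonalizes $F$ on $\Pi_i$. It has condition number $O(r_i^{-1/2})$, and

$$V^{-1}\partial_{\bar z}V=O(r_i^{-1}),\qquad\nabla^2\sqrt q=O(r_i^{-3/2}).$$

These bounds hold across $z=0$, by (2.2) and because $q$ is even. Hence, up to an error $O(r_i^{-1}+L^2r_i^{-3/2})=o(r_i^{-1/2}E')$, the operator $V^{-1}\mathcal DV$ is a direct sum of two Landau operators. Their fields are $\pm\alpha\Delta\Phi(\zeta_i)$, where $\zeta_i\in\Pi_i$. Therefore

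$$n_i\le|\Pi_i|\Big(\frac{\alpha\,\Delta\Phi(\zeta_i)}{2\pi}+\frac{C\alpha}{Lr_i}\Big).$$

By Lemma 2.5 these terms add up to $(2\sqrt3+O(L^{-1/2})+o(1))\alpha$.

The remaining parallelograms have total area $O(\alpha^{-4/5})$. On them one of $f_\pm$ is $O(\alpha^{-2/5})$. Conjugation by a constant diagonal matrix of condition number $\alpha^{1/5}$ therefore makes $\alpha F=O(\alpha^{4/5})$. Comparing with $\partial_{\bar z}$, they contribute $O(\alpha^{8/5}\alpha^{-4/5})=o(\alpha)$. Let $L\to\infty$. ∎

## Appendix: proof of Lemma 2.1

For real $w$ we have $h_-(z,w)=\overline{h_+(\bar z,w)}$, so it suffices to treat $h_+$. By (2.2),

$$h_+=3\kappa e^{-i\pi/6}z+\tfrac32\kappa^2e^{i\pi/3}w^2+o(|z|+w^2).$$

Since $|\arg z|\le\pi/6$ on $T_0$, this proves the lemma near $(0,0)$. It remains to show that $\operatorname{Re}h_+>0$ at all other points. As $\operatorname{Re}h_+$ is harmonic in $z$, we need only consider $z\in[\bar\varrho,\varrho]$ and the two spokes of $T_0$.

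Write $z=x+iy$, $X=\pi x/3$, $Y=\pi y/\sqrt3$ and $t=\pi w/3\in[0,\pi/3]$. Then $\mathcal E:=e^{-\kappa y/2}\operatorname{Re}h_+$ is given by

$$\mathcal E=e^{-\sqrt3Y}\cos\big(2X+2t-\tfrac{2\pi}3\big)+e^{\sqrt3(X-t)}\cos(X+t-Y)+e^{\sqrt3(t-X)}\cos\big(X+t+Y-\tfrac{2\pi}3\big).$$

*The point $z=0$.* Here $f(0,w)=3\sum_{n\equiv2\ (3)}(i\kappa w)^n/n!=-\frac32(\kappa w)^2(1+\epsilon)$ with $|\epsilon|<\frac14$. Hence $\operatorname{Re}h_+\ge\frac38(\kappa w)^2$.

*The segment $[\bar\varrho,\varrho]$.* Put $p=t-\frac\pi6\in[-\frac\pi6,\frac\pi6]$ and $\theta=\frac\pi3-Y\in[-\frac\pi6,\frac{5\pi}6]$. Then

$$\mathcal E=e^{-\sqrt3Y}\cos2p+2\cos\theta\cos p\cosh\sqrt3p+2\sin\theta\sin p\sinh\sqrt3p.$$

For $\theta\le0$, all three terms in the first formula for $\mathcal E$ are positive. For $0\le\theta\le\frac\pi2$, all terms in the second formula are nonnegative and the first is positive. For $\theta=\frac\pi2+\epsilon$ with $\epsilon>0$, the first term exceeds $e^{\sqrt3\epsilon}>4\epsilon$, the second is at least $-3\epsilon$, and the third is nonnegative.

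*The upper spoke.* Here $Y=X$. With $\xi=2X\in(0,\frac\pi3]$,

$$e^{\sqrt3X}\mathcal E=\cos\big(\xi+2t-\tfrac{2\pi}3\big)+e^{\sqrt3(\xi-t)}\cos t+e^{\sqrt3t}\cos\big(\xi+t-\tfrac{2\pi}3\big).$$

As long as $\xi+2t\le\frac{2\pi}3$, this increases strictly in $\xi$ from its nonnegative value at $z=0$. For $\xi+2t>\frac{2\pi}3$, all three terms are positive.

*The lower spoke.* Here $Y=-X$, and

$$e^{-\sqrt3X}\mathcal E=\Big[\cos\big(\xi+2t-\tfrac{2\pi}3\big)+e^{-\sqrt3t}\cos(\xi+t)\Big]+e^{\sqrt3(t-\xi)}\cos\big(t-\tfrac{2\pi}3\big).$$

If $t\ge\frac\pi6$, the three terms are at least $\frac12$, greater than $-\frac12$, and nonnegative, respectively.

If $t<\frac\pi6$, the last term is negative and concave in $\xi$. By the cases already treated, the whole expression is nonnegative at $\xi=0$ and positive at $\xi=\frac\pi3$. The bracket is therefore positive at both ends. It is a sinusoid in $\xi$, so it is positive and concave in between. Hence the whole expression is concave, and it is positive on $(0,\frac\pi3]$. ∎

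## References

[BEWZ] S. Becker, M. Embree, J. Wittsten, M. Zworski, *Mathematics of magic angles in a model of twisted bilayer graphene*, Probab. Math. Phys. 3 (2022).

[BHZ1] S. Becker, T. Humbert, M. Zworski, *Fine structure of flat bands in a chiral model of magic angles*, arXiv:2208.01628.

[BHZ2] S. Becker, T. Humbert, M. Zworski, *Degenerate flat bands in twisted bilayer graphene*, arXiv:2306.02909.

[BM] R. Bistritzer, A. MacDonald, *Moiré bands in twisted double-layer graphene*, PNAS 108 (2011).

[Ca] L. Caffarelli, *The obstacle problem revisited*, J. Fourier Anal. Appl. 4 (1998).

[CdV] Y. Colin de Verdière, *L'asymptotique de Weyl pour les bouteilles magnétiques*, Comm. Math. Phys. 105 (1986).

[DZZ] S. Dyatlov, H. Zeng, M. Zworski, *WKB structure in a scalar model of flat bands*, arXiv:2508.18021.

[Hö] L. Hörmander, *An Introduction to Complex Analysis in Several Variables*, 3rd ed., North-Holland, 1990.

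[HSV] M. Hitrik, J. Sjöstrand, M. Vogel, *Weyl laws for exponentially small singular values of the $\bar\partial$ operator*, preprint, 2025.

[HZ] M. Hitrik, M. Zworski, *Classically forbidden regions in the chiral model of twisted bilayer graphene*, with an appendix by Z. Tao and M. Zworski, arXiv:2310.19140.

[LLD] J. Liu, J. Liu, X. Dai, *Pseudo Landau level representation of twisted bilayer graphene*, Phys. Rev. B 99 (2019).

[OT] T. Ohsawa, K. Takegoshi, *On the extension of $L^2$ holomorphic functions*, Math. Z. 195 (1987).

[SGG] P. San-Jose, J. González, F. Guinea, *Non-Abelian gauge potentials in graphene bilayers*, Phys. Rev. Lett. 108 (2012).

[SV] J. Sjöstrand, M. Vogel, *Tunneling for the $\bar\partial$-operator*, Vietnam J. Math. 52 (2024).

[TKV] G. Tarnopolsky, A. Kruchkov, A. Vishwanath, *Origin of magic angles in twisted bilayer graphene*, Phys. Rev. Lett. 122 (2019).

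[Wa] J. B. Walsh, *Continuity of envelopes of plurisubharmonic functions*, J. Math. Mech. 18 (1968).

[Zw] M. Zworski, *Mathematical results on the chiral models of twisted bilayer graphene*, with an appendix by M. Yang and Z. Tao, J. Spectr. Theory 14 (2024), 1063–1107.
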